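\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathcal E}
\newcommand{\HH}{\mathbf H}
\newcommand{\eps}{\varepsilon}
\newcommand{\PV}{\mathrm{PV}}
\newcommand{\Exc}{\operatorname{Exc}}
\newcommand{\sgn}{\operatorname{sign}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title[Nonlocal minimal surfaces with Neumann conditions]{Nonlocal minimal surfaces with Neumann conditions: regularity up to the boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study minimizers of the fractional perimeter in a container $\Omega\subset\R^n$ with free exterior data, which is the geometric version of the nonlocal Neumann problem. We also study minimizers of the fractional capillarity energy. For both problems and all $s\in(0,1)$, we show that an interface which is flat near $\partial\Omega$ is $C^{1,\alpha}$ up to the boundary, with constants that do not degenerate as $s\uparrow1$.

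It follows that, for $s$ close to $1$, minimizing nonlocal free boundary surfaces have no singularities in $\overline\Omega$ when $n\le7$, and cross $\partial\Omega$ orthogonally. For $s$ close to $1$ and $n\le 4$, fractional droplets have no singularities and satisfy Young's law along the whole contact line.
\end{abstract}

\maketitle

\section{Introduction and main results}

Let $\Omega\subset\R^n$, $n\ge2$, be a bounded domain, let $s\in(0,1)$, and set
\[
K(h)=\frac{1-s}{|h|^{n+s}},\qquad I(A,B)=\int_A\int_BK(x-y)\,dy\,dx .
\]
We consider minimizers of the fractional perimeter
\begin{equation}\tag{N}
\E(E)=I(E\cap\Omega,E^c)+I(E\setminus\Omega,\Omega\setminus E),\qquad E\subset\R^n,
\end{equation}
when nothing is prescribed outside $\Omega$. If the volume $|E\cap\Omega|$ is fixed and $\partial E$ is smooth, they solve
\begin{equation}\label{EL}
\left\{\begin{array}{rcll}
\PV\int_{\R^n}(\chi_{E^c}-\chi_E)(y)K(x-y)\,dy&=&\text{const}&\text{on }\partial E\cap\Omega,\\[1mm]
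\int_{\Omega}(\chi_{E^c}-\chi_E)(y)K(x-y)\,dy&=&0&\text{on }\partial E\setminus\overline\Omega .
\end{array}\right.
\end{equation}
Critical points of (N) were introduced in \cite{BDV} under the name of nonlocal free boundary minimal surfaces. They are the geometric counterpart of the Neumann problem for the fractional Laplacian, in three respects.

\smallskip
\noindent$\bullet$ The functional (N) is the energy of the Neumann problem of \cite{DRV}, restricted to characteristic functions. With fixed exterior data it gives the nonlocal minimal surfaces of \cite{CRS}.

\smallskip
\noindent$\bullet$ The linearization of \eqref{EL} at a hyperplane orthogonal to a flat wall is
\begin{equation}\label{lin}
(-\Delta)^{\frac{1+s}2}w=0\quad\text{in }\R^{n-1}_+,\qquad \mathcal N_{\frac{1+s}2}w=0\quad\text{in }\R^{n-1}_-,
\end{equation}
where $\mathcal N$ is the nonlocal normal derivative of \cite{DRV}.

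\smallskip
\noindent$\bullet$ As $s\uparrow1$, one recovers the relative perimeter in $\Omega$, and hence classical free boundary surfaces.

\smallskip
Our purpose is to prove that minimizers are regular where they meet $\partial\Omega$.

\subsection{Main results}

Boundary regularity for the linear Neumann problem was first obtained by Audrito, Felipe-Navarro and Ros-Oton \cite{AFR}, and the optimal exponent was found in \cite{DRVW}. For the nonlinear problem, the regularity inside $\Omega$ follows from \cite{CRS,CG,CV}. We know of no result giving regularity of minimizers of (N) on $\partial\Omega$.

For a ball $B$, let $\E(E;B)$ be the part of the energy coming from pairs with at least one point in $B$. We say that $E$ is a \emph{$\Lambda$-minimizer in $B$} if $\E(E;B)<\infty$ and
\[
\E(E;B)\le\E(F;B)+\Lambda|(E\Delta F)\cap\Omega|\qquad\text{whenever }E\Delta F\subset B .
\]
It is an \emph{almost minimizer} if, for some $\Lambda$ and $r_0>0$, this holds in all balls of radius $r_0$. Volume-constrained minimizers of $\E(E)+\int_{E\cap\Omega}g$, with $g\in L^\infty$, are almost minimizers; see Remark \ref{rem-vol}. Sets are identified up to measure zero, and $\partial E$ is the support of $\nabla\chi_E$. The \emph{interface} $M$ is the closure of $\partial E\cap\Omega$.

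\begin{thm}\label{thm-N}
Let $n\le7$. There is $s_*=s_*(n)<1$ with the following property. Let $s\in[s_*,1)$, let $\Omega\subset\R^n$ be any bounded $C^{1,1}$ domain, and let $E$ be any almost minimizer of {\rm(N)}.

Then, for every $\alpha<s/2$, $\partial E$ is a $C^{1,\alpha}$ hypersurface in a neighborhood of $\overline\Omega$, and it is orthogonal to $\partial\Omega$ wherever they meet.

If $n\ge8$, $d>n-8$ and $s\ge s_*(n,d)$, the same holds near every point of $\overline\Omega$ outside a closed set $\Sigma$ with $\mathcal H^d(\Sigma)=0$.
\end{thm}

In particular, minimizers do not stick to the wall, and the inner and outer parts of $\partial E$ join without a corner. The restriction $n\le7$ is the one of the classical theory \cite{Gr}.

\subsection{Fractional capillarity}

The same proof applies to the capillarity energy of Maggi and Valdinoci \cite{MV},
\begin{equation}\tag{C}
\E(E)=I(E,\Omega\setminus E)+\sigma I(E,\Omega^c),\qquad E\subset\Omega,\quad \sigma\in(-1,1).
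\end{equation}
Almost minimizers are defined as above, with competitors $F\subset\Omega$. The linearized problem is now the Neumann problem for the \emph{regional} fractional Laplacian of order $1+s$, studied in \cite{AFR,Fall2,FR}.

It is proved in \cite{MV} that a minimizer which is regular up to the wall meets it at an angle $\theta=\theta(s,\sigma)\in(0,\pi)$. This fractional Young's law can be written as
\begin{equation}\label{young}
\int_0^\theta\sin^s\vartheta\,d\vartheta=\frac{1+\sigma}2\int_0^\pi\sin^s\vartheta\,d\vartheta .
\end{equation}
Dipierro, Maggi and Valdinoci \cite{DMV} found a boundary monotonicity formula and classified the minimizing cones in the plane. They left two questions open: a boundary regularity criterion, and the rigidity of cones in higher dimensions. Classical droplets are regular for $n=3$ by Taylor's theorem \cite{Tay}, and for $n=4$ by \cite{CEL}. We obtain the nonlocal version of both results.

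\begin{thm}\label{thm-C}
Let $n\le4$ and $\sigma\in(-1,1)$. There is $s_*=s_*(n,\sigma)<1$ with the following property. Let $s\in[s_*,1)$, let $\Omega\subset\R^n$ be any bounded $C^{1,1}$ domain, and let $E$ be any almost minimizer of {\rm(C)}.

Then, for every $\alpha<s$, $M$ is a $C^{1,\alpha}$ hypersurface with boundary $M\cap\partial\Omega$, and \eqref{young} holds at every point of $M\cap\partial\Omega$.

If $n\ge5$, $d>n-5$ and $s\ge s_*(n,\sigma,d)$, the same holds outside a closed set $\Sigma$ with $\mathcal H^d(\Sigma)=0$. When $|\sigma|$ is small, the numbers $4$ and $5$ can be replaced by $7$ and $8$.
\end{thm}

\subsection{A regularity criterion, uniform in $s$}

Both theorems come from the next one, which holds for every order. For (N) we set $\sigma=0$, so that $\theta=\pi/2$. We write $\bar x=(x_1,\dots,x_{n-1})$.

\begin{thm}\label{thm-eps}
Let $s_0\in(0,1)$. Let $0<\alpha<s_0/2$ in case {\rm(N)} and $0<\alpha<s_0$ in case {\rm(C)}. There are $\eps_0,\rho,C>0$, depending only on $n,\sigma,s_0,\alpha$, such that the following holds for all $s\in[s_0,1)$.

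Let $\Omega\cap B_1=\{x_n>\gamma(\bar x)\}\cap B_1$, with $\gamma(0)=0$, $\nabla\gamma(0)=0$ and $|D^2\gamma|\le1$. Let $E$ be a $1$-minimizer in $B_1$ with
\[
\big|\big(E\Delta\{x_1<-x_n\cot\theta\}\big)\cap\Omega\cap B_1\big|\le\eps_0 .
\]
Then there is a function $u$ with $\|u\|_{C^{1,\alpha}}\le C$ such that
\[
E=\{x_1<u(x_2,\dots,x_{n-1},x_n-\gamma(\bar x))\}
\]
in $B_\rho$ in case {\rm(N)}, and in $\Omega\cap B_\rho$ in case {\rm(C)}. Moreover, the contact angle is $\theta$ at every point of $M\cap\partial\Omega\cap B_\rho$.
\end{thm}

This is the boundary version of the flatness theorem of \cite{CRS} and of its uniform version in \cite{CV}. For (C) it gives the criterion asked for in \cite{DMV}. The classical counterpart is in \cite{Tay,DPM}.

The proofs in \cite{CRS,CV} use viscosity methods and a Harnack inequality. From them we keep the induction in which flatness is assumed at all larger scales, but our compactness argument is variational. The calibration of Cabr\'e \cite{Cab} and Pagliari \cite{Pag} gives a Caccioppoli inequality in which no boundary term appears. Its left-hand side is subadditive with respect to translations, so a dyadic argument in the spirit of \cite{BBM} compensates for the factor $1-s$. This allows us to identify the blow-up as a \emph{weak} solution of the linear Neumann problem. It also yields a De Giorgi iteration that gives uniform convergence.

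\begin{rem}
The threshold $s_*$ comes from compactness and is not explicit. For smaller $s$ we do not exclude singular points, and for (N) we know of no monotonicity formula. The exponent $s/2$ enters only through Theorem \ref{thm-liou}. Some restriction is to be expected, since \eqref{lin} has oscillating solutions with growth below the order of the operator when $s$ is close to $1$ \cite{DRVW}.
\end{rem}

\subsection{Organization of the paper}

Section \ref{sec2} puts both problems in a common form and contains the calibration inequality. Density estimates are proved in Section \ref{sec3}, and the linear Liouville theorem in Section \ref{sec4}. Section \ref{sec5} contains the linearization and the De Giorgi iteration. The three theorems are deduced in Section \ref{sec6}.

\section{An equivalent problem in a half-space}\label{sec2}

From now on $\sigma,s_0,\alpha$ are as in Theorem \ref{thm-eps}, $s\in[s_0,1)$, and $\alpha'\in(\alpha,s_0)$ is fixed. Constants do not depend on $s$ unless this is clear from the context. We write $m=n-1$ and $x=(t,z)\in\R\times\R^m$, so that $x_n=z_m$. We set $H=\{x_n>0\}$ and $z'=(z_1,\dots,z_{m-1})$.

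\subsection{Flattening the wall}

Let $\gamma:\R^{n-1}\to\R$ satisfy $|\nabla\gamma|\le1$ and $|D^2\gamma|\le\lambda\le1$. The map $\Phi(x)=x+\gamma(\bar x)e_n$ is bi-Lipschitz, preserves volume, and sends $H$ onto the epigraph of $\gamma$. Define
\[
k(x,y)=\begin{cases}0&\text{if }x,y\in H^c,\\ K(\Phi(x)-\Phi(y))&\text{otherwise,}\end{cases}
\]
and compute $I$ with the kernel $k$ from now on. Let $X=\R^n$ in case (N) and $X=H$ in case (C). Both energies become
\[
\E(E)=I(E,X\setminus E)+\sigma I(E,X^c),\qquad E\subset X .
\]

\begin{defi}
Let $|A|_s=|A\cap H|+(1-s)|A\setminus H|$. A set $E\subset X$ is a \emph{$(\Lambda,\lambda)$-minimizer} in a ball $B$ if $\E(E;B)<\infty$ and $\E(E;B)\le\E(F;B)+\Lambda|E\Delta F|_s$ for all $F\subset X$ with $E\Delta F\subset B$.
\end{defi}

If $E$ is a $(\Lambda,\lambda)$-minimizer in $B$, then $E/r$ is an $(r^s\Lambda,r\lambda)$-minimizer in $B/r$, and $X\setminus E$ is a $(\Lambda,\lambda)$-minimizer for the coefficient $-\sigma$.

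If $B$ has radius $\rho$, each of its points interacts with $\R^n\setminus2B$ by at most $C(1-s)\rho^{-s}$. Hence \emph{changing $E$ or the container outside $2B$ increases $\Lambda$ by at most $C\rho^{-s}$}. In particular, in the setting of Theorem \ref{thm-eps} we can cut off $\gamma$, flatten the wall and dilate by $1/r$. For small $r$ this gives a $(Cr^s,Cr)$-minimizer in $B_{c/r}$ with $\nabla\gamma(0)=0$.

Comparing $E$ with $E\cup A$ gives
\begin{equation}\label{oneside}
I(A,E)\le I(A,X\setminus(E\cup A))+\sigma I(A,X^c)+\Lambda|A|_s\quad\text{for }A\subset(B\cap X)\setminus E .
\end{equation}
In case (N), exterior points do not interact with each other. Thus, setting
\[
\mathcal N_E(x)=\int_H(\chi_{E^c}-\chi_E)(y)\,k(x,y)\,dy,
\]
we have for a.e. $x\in B\setminus H$
\begin{equation}\label{ext}
\mathcal N_E(x)<-\Lambda(1-s)\ \Rightarrow\ x\in E,\qquad \mathcal N_E(x)>\Lambda(1-s)\ \Rightarrow\ x\notin E .
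\end{equation}
For a $\Lambda$-minimizer of the original problem, \eqref{ext} holds with $0$ in place of $\Lambda$.

\begin{rem}\label{rem-vol}
The volume constraint is removed in the usual way; see \cite{MV} for (C). Let $0<|E\cap\Omega|<|\Omega|$. Choose two balls with disjoint closures in $\Omega$, in each of which $\chi_E$ is not constant, and vector fields $T_i$ supported in them with $\int_E\operatorname{div}T_i\ne0$. A sufficiently small ball containing $E\Delta F$ misses one of them. The corresponding flow restores the volume of $F$ in a time $\tau=O(|(E\Delta F)\cap\Omega|)$. It preserves $\Omega$ and multiplies the kernel by $1+O(\tau)$. Since we may assume $\E(F)\le\E(E)$, the energy changes by $O(\tau)$.
\end{rem}

\subsection{The curvature of a graph}

For $|q|\le1$ let $A_qh=h+(q\cdot\bar h)e_n$ and $K_q(h)=K(A_qh)$. If $q=\nabla\gamma(\bar x)$, then $|\Phi(x+h)-\Phi(x)-A_qh|\le\lambda|h|^2/2$. So, unless both points are in $H^c$,
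\[
|k(x,x+h)-K_q(h)|\le C(1-s)\min\{1,\lambda|h|\}\,|h|^{-n-s}.
\]
Replacing $k(x,x+h)$ by $K_q(h)$ in the integral of a bounded function therefore produces an error of at most
\begin{equation}\label{freeze}
C\lambda^{\alpha'}\quad\text{if }x\in H,\qquad\qquad C(1-s)\lambda^{\alpha'}|x_n|^{\alpha'-s}\quad\text{if }x\notin H .
\end{equation}

For $a\in\R^m$, and writing $h=(h_1,\xi)\in\R\times\R^m$, define
\[
Y(q,a)=\int_{\{\xi_m<-1\}}\big(\sigma-\sgn(h_1-a\cdot\xi)\big)|A_qh|^{-n-s}\,dh .
\]
This function is smooth in $(q,a)$, with bounds that are uniform in $s$ on bounded sets, and
\begin{equation}\label{dY}
\nabla_aY(q,a)=-2\int_{\{\xi_m>1\}}\xi\,|A_q(a\cdot\xi,\xi)|^{-n-s}\,d\xi .
\end{equation}
In particular $\partial_{a_m}Y\le-c<0$ for bounded $a$. Let $\vartheta$ be the opening of the wedge $A_q(H\cap\{t<a\cdot z\})$. Change variables by $A_q$, integrate along the edge of the wedge, and use polar coordinates in the remaining plane. This shows that $Y(q,a)$ is a positive multiple of $(1+\sigma)\int_0^\pi\sin^s-2\int_0^\vartheta\sin^s$. Thus \emph{$Y(q,a)=0$ if and only if $\vartheta=\theta(s,\sigma)$}.

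Let $\psi\in C^2(\R^m)$ have bounded Hessian and growth $O(|z|^{1+\alpha})$, and let $\varphi(t,z)=t-\psi(z)$. For $x\in X$ define
\[
\HH_\psi(x)=\PV\int_X\sgn(\varphi(y)-\varphi(x))\,k(x,y)\,dy+\sigma\int_{X^c}k(x,y)\,dy .
\]
Note that $\HH_{\psi+c}=\HH_\psi$ for constants $c$. In case (N) with $z_m>0$, set $\iota(z)=0$ and $D(z)=\R^m$. Otherwise set $\iota(z)=1$ and $D(z)=\R^m_+$.

\begin{lem}\label{lem-H}
Let $q=\nabla\gamma(\bar x)$, $b=\nabla\psi(z)$ and $R(\xi)=\psi(z+\xi)-\psi(z)-b\cdot\xi$. Up to an error bounded by \eqref{freeze},
\[
\HH_\psi(x)=\iota(z)(1-s)|z_m|^{-s}\,Y(q,b)-2\int_{\{z+\xi\in D(z)\}}\int_0^{R(\xi)}K_q(b\cdot\xi+\tau,\xi)\,d\tau\,d\xi .
\]
The truncated integrals that define $\HH_\psi$ are bounded by $C(1+|z_m|^{-s})$ on bounded sets.
\end{lem}

\begin{proof}
Replace $k$ by $K_q$. The double integral converges absolutely, and is the effect of replacing $\psi$ by its tangent plane at $z$. For the plane, $\sgn(h_1-b\cdot\xi)K_q(h)$ is odd, so its integral outside any ball centered at $0$ vanishes. What remains is zero when $\iota=0$. When $\iota=1$, it is the integral of $(\sigma-\sgn(h_1-b\cdot\xi))K_q(h)$ over $\{\xi_m<-|z_m|\}$, and we conclude by scaling. The same computation bounds the truncated integrals.
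\end{proof}

The following inequality is our only use of minimality in the proof of the improvement of flatness, apart from \eqref{ext}.

\begin{lem}\label{lem-cal}
Let $E$ be a $(\Lambda,\lambda)$-minimizer in $B$, and assume that $A=(\{\varphi<0\}\cap X)\setminus E$ is contained in $B$. Then
\[
\Exc(\psi):=\int_A\int_{E\cap\{\varphi(y)>\varphi(x)\}}k(x,y)\,dy\,dx\le\frac12\int_A\HH_\psi+\frac\Lambda2|A|_s .
\]
\end{lem}

\begin{proof}
We have $I(A,X\setminus A)<\infty$, because $E$ has finite energy in $B$ and $\{\varphi<0\}\cap B$ has finite perimeter. Truncate the kernel near the diagonal. The contribution of $A\times A$ to $\int_A\HH_\psi$ then vanishes by antisymmetry, and by dominated convergence
\[
\int_A\HH_\psi=\int_A\int_{X\setminus A}\sgn(\varphi(y)-\varphi(x))\,k(x,y)\,dy\,dx+\sigma I(A,X^c).
\]
The sign is $+1$ when $y\in X\setminus(E\cup A)$. So the right-hand side equals
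\[
I(A,X\setminus(E\cup A))-I(A,E)+2\Exc(\psi)+\sigma I(A,X^c),
\]
and the lemma follows from \eqref{oneside}.
\end{proof}

\section{Density estimates}\label{sec3}

For (C) and fixed $s$, density estimates are due to \cite{MV}. We need them with uniform constants. We also need them for (N), where they must be stated in terms of the part of $E$ inside the container.

\begin{lem}\label{lem-dens}
Let $x_0\in\overline H$ and $r\le1$, and let $E$ be a $(1,1)$-minimizer in $B_r(x_0)$. Then $G=E\cap H\cap B_{r/2}(x_0)$ satisfies $I(G,G^c)\le Cr^{n-s}$. Moreover, if $|E\cap H\cap B_r(x_0)|\le c\,r^n$, then $|G|=0$. The same holds with $H\setminus E$ in place of $E$.
\end{lem}

\begin{proof}
By scaling, $r=1$. We first show that every bounded $A\subset H$ satisfies
\begin{equation}\label{hardy}
I(A,H^c)\le I(A,H\setminus A)+C|A| .
\end{equation}
For $x\in H$, the evenness of $K_q$ and \eqref{freeze} give
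\[
\int_{H\setminus B_\delta(x)}\sgn(y_n-x_n)\,k(x,y)\,dy\ge\int_{H^c\setminus B_\delta(x)}k(x,y)\,dy-C .
\]
Integrate over $A$. The pairs in $A\times A$ cancel on the left, and \eqref{hardy} follows as $\delta\to0$.

Let $\rho\le1$ and $U_\rho=\{|x-x_0|+L(x_n)_-<\rho\}$, with $L$ a large constant. Set $A=E\cap U_\rho$, $A^+=A\cap H$, $A^-=A\setminus H$, and
\[
P=I(A^+,H\setminus A),\qquad W=I(A^+,H^c).
\]
Comparing $E$ with $E\setminus A$ and adding $I(A,E\setminus A)$ to both sides, we get
\[
I(A,X\setminus A)+\sigma I(A,X^c)\le2I(A,U_\rho^c)+|A|_s .
\]
In case (C), $A^-$ is empty and the left-hand side is $P+\sigma W$. In case (N), the left-hand side is at least $P+I(A^-,H\setminus A)$. A point $x\in A^-$ has $L|x_n|<1$, and is at distance at least $L|x_n|$ from $H\setminus U_\rho$. Since $\int_Hk(x,y)\,dy\ge c(1-s)|x_n|^{-s}$, we can fix $L$ so that
\[
2I(A^-,U_\rho^c)+(1-s)|A^-|\le\tfrac12I(A^-,H)\le\tfrac12I(A^-,H\setminus A)+\tfrac12W .
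\]
In both cases $P-\max\{|\sigma|,\frac12\}W\le2I(A^+,U_\rho^c)+|A^+|$. Together with \eqref{hardy}, this yields
\[
I(A^+,(A^+)^c)=P+W\le C\int_{A^+}\Big(1+\frac{1-s}{(\rho-|x-x_0|)^s}\Big)dx .
\]
The energy bound follows by taking $\rho=1/2$.

By the fractional Sobolev inequality of \cite{MS}, $|A^+|^{1-s/n}\le C\,I(A^+,(A^+)^c)$ with $C$ independent of $s$. Let $V(\rho)=|E\cap H\cap B_\rho(x_0)|$. Integrating in $\rho\in(\rho_1,\rho_2)$, we obtain
\[
(\rho_2-\rho_1)V(\rho_1)^{1-s/n}\le CV(\rho_2).
\]
If $V(1)\le1$, the numbers $V_i=V(\frac12+2^{-i-1})$ thus satisfy $V_{i+1}\le C^{i+1}V_i^{1+s_0/n}$. They tend to $0$ when $V(1)$ is small.
\end{proof}

\begin{cor}\label{cor-trap}
Let $E_j$ be $(\Lambda_j,\lambda_j)$-minimizers of order $s_j\in[s_0,1)$ in $B_{R_j}$, with $R_j\to\infty$, $\Lambda_j,\lambda_j\to0$ and $\nabla\gamma_j(0)=0$. Let $P_j=\{t<-z_m\cot\theta(s_j,\sigma)\}$, and assume that $|(E_j\Delta P_j)\cap H\cap B_R|\to0$ for all $R$.

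Then, for every $\eps>0$ and all large $j$, the sets $E_j$ and $P_j$ coincide in $\{x\in X\cap B_2:\operatorname{dist}(x,\partial P_j)>\eps\}$.
\end{cor}

\begin{proof}
Inside $H$ this follows from Lemma \ref{lem-dens}, with any ball in place of $B_2$. In case (N), let $x\in B_2\setminus H$ with $t<-\eps$; the case $t>\eps$ is symmetric. Since $H\cap B_{\eps/2}(x)\subset E_j$,
\[
(1-s_j)^{-1}\mathcal N_{E_j}(x)\le-c|x_n|^{-s_j}+C\eps^{-s_j}<-1\qquad\text{if }|x_n|\le\delta_0(\eps).
\]
If $|x_n|\ge\delta_0$, the left-hand side differs by $o(1)$ from the same quantity for $P_j$ and $\gamma=0$, which is at most $-c(\eps,\delta_0)<0$. In both cases $x\in E_j$, by \eqref{ext}.
\end{proof}

\section{A Liouville theorem for the linearized problems}\label{sec4}

In this section $s\in(0,1]$, and $D$ is either $\R^m$ or $\R^m_+$. Let $Q=D\times D$ in case (C), and $Q=\R^{2m}\setminus(D^c\times D^c)$ in case (N). With $\mu(\xi)=|\xi|^{-n-s}$, set
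\begin{equation}\label{B}
\mathcal B(u,v)=\begin{cases}
\displaystyle\frac{1-s}2\iint_Q(u(z)-u(\zeta))(v(z)-v(\zeta))\,\mu(z-\zeta)\,dz\,d\zeta&\text{if }s<1,\\[3mm]
\displaystyle\frac12\int_D\int_{S^{m-1}}\partial_\omega u\,\partial_\omega v\,\mu(\omega)\,d\omega\,dz&\text{if }s=1 .
\end{cases}
\end{equation}
We say that $w$ has locally finite energy if $\mathcal B(\chi w,\chi w)<\infty$ for all $\chi\in C^\infty_c(\R^m)$.

\begin{thm}\label{thm-liou}
Let $0<\alpha<s/2$ in case {\rm(N)} and $0<\alpha<s$ in case {\rm(C)}. Assume that $w$ has locally finite energy, that $|w|\le C(1+|z|)^{1+\alpha}$, and that $\mathcal B(w,\phi)=0$ for all $\phi\in C_c^\infty(\R^m)$.

Then $w$ is affine in $D$. If $D=\R^m_+$, it does not depend on $z_m$.
\end{thm}

The growth allowed here is larger than in \cite[Theorem 5.1]{AFR}. Results of this type were obtained in \cite{Fall2,FR} for (C) and in \cite{DRVW} for (N). In particular, the use of the Mellin transform, the formula for $f$ below and its zero-free strip in case (N) are due to \cite{DRVW}. We include a proof that covers both cases in the form we need.

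\begin{proof}
If $s=1$, then $w$ is harmonic, after an even reflection if $D=\R^m_+$. If $s<1$ and $D=\R^m$, we use that entire solutions of the fractional Laplace equation are affine \cite{Fall1}. So let $s<1$ and $D=\R^m_+$.

\emph{Step 1: reduction to one variable.} In case (N), test functions supported in $D^c$ give $\mathcal N_{(1+s)/2}w=0$ there. By \cite[Lemma A.2]{AFR}, $w$ is then a weak Neumann solution for the regional reformulation used in that paper. In both cases we can apply \cite[Proposition 5.10, Lemma 5.11 and the proof of Theorem 5.1]{AFR}. They state that a weak Neumann solution in the half-space, of order larger than $1$ and with growth exponent below the order, has the form $w_0(z_m)+\sum_{i<m}z_iw_i(z_m)$, where each $w_i$ is a weak Neumann solution on the half-line.

It is thus enough to show that $u$ is constant whenever $|u|\le C(1+x)^{1+\alpha}$ and
\begin{equation}\label{1D}
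\int_0^\infty\!\!\int_0^\infty(u(x)-u(y))(\phi(x)-\phi(y))\,\mathbf k(x,y)\,dx\,dy=0\quad\text{for all }\phi\in C_c^\infty([0,\infty)).
\end{equation}
Here $\mathbf k=|x-y|^{-2-s}$ in case (C), and in case (N)
\[
\mathbf k(x,y)=|x-y|^{-2-s}+(1+s)\int_0^\infty\frac{r^{1+s}\,dr}{(x+r)^{2+s}(y+r)^{2+s}} .
\]
Averaging dilates of $u$, we may assume that $u$ is smooth in $(0,\infty)$, with $|x^iu^{(i)}|\le C_i(1+x)^{1+\alpha}$. Then
\[
\mathcal Lu(x):=\PV\int_0^\infty(u(x)-u(xy))\,\mathbf k(1,y)\,dy=0\qquad\text{for }x>0 .
\]

\emph{Step 2: the symbol.} For $-1<\re\beta<1+s$ we have $\mathcal Lx^\beta=f(\beta)x^\beta$. Write $\beta=\frac s2+\xi$ and $b=\Gamma(1+\beta)\Gamma(1+s-\beta)/\Gamma(1+s)$. The Beta integral and the reflection formula give
\[
(1+s)f(\beta)=\frac{b\cos\pi\xi}{\cos(\pi s/2)}-\begin{cases}1&\text{in case (C),}\\ b^2&\text{in case (N).}\end{cases}
\]
By Stirling's formula, $|f(\beta)|\ge c|\im\beta|^{1+s}$ for large $|\im\beta|$. Let $p=1+\frac s2$. We claim that the only zeros of $f$ are the simple zeros $\beta=0$ and $\beta=s$, in the strip $|\re\xi|<p$ for (C) and in the strip $|\re\xi|\le1$ for (N).

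Let $\Pi_c(\xi)=\prod_{i\ge0}(1-\xi^2/(c+i)^2)$. Then $\cos\pi\xi=\Pi_{1/2}$, and $b$ is a positive multiple of $1/\Pi_p$. So the zeros of $f$ are the solutions of $F(\xi)=F(s/2)>0$, where $F=\Pi_{1/2}/\Pi_p$ for (C) and $F=\Pi_{1/2}\Pi_p$ for (N).

As a function of $\xi^2\in\R$, $F$ is positive with negative derivative for $\xi^2<\frac14$, and it is nonpositive at the other real points of the strip. By symmetry, it remains to consider $\xi=x+iy$ with $x,y>0$. The function
\[
\vartheta(c)=-\arg(1-\xi^2/c^2)=\arg(c-x+iy)-\arg(c+x+iy)
\]
takes values in $(0,\pi)$ and decreases in $c$. In case (C), since $\frac12<p<\frac32$,
\[
-\arg F=\sum_i\big(\vartheta(\tfrac12+i)-\vartheta(p+i)\big)\in(0,\pi).
\]
In case (N) we have $x\le1$, and a telescoping sum gives
\[
\sum_i\vartheta(c+i)\le\arg(c-1+iy)+\arg(c+iy).
\]
The right-hand side equals $\pi$ for $c=\frac12$ and is less than $\pi$ for $c=p$. Hence $-\arg F\in(0,2\pi)$. In neither case is $F(\xi)$ positive, and the claim follows.

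\emph{Step 3: conclusion.} Use a smooth cutoff to write $u=u_0+u_\infty$, with $u_0=0$ for large $x$ and $u_\infty=0$ for small $x$. Let $R=\mathcal Lu_0=-\mathcal Lu_\infty$. Since $\mathbf k(1,y)\le C|1-y|^{-2-s}(1+|\log y|)$, we have $R=O(x^{1+s}|\log x|)$ at $0$ and $R=O(x^{-1}\log x)$ at infinity. So the Mellin transform $\hat R(\beta)=\int_0^\infty R\,x^{-\beta-1}dx$ is holomorphic in $-1<\re\beta<1+s$, and bounded in closed substrips.

We have $\hat R=f\hat u_0$ on $\re\beta=-\frac12$, and $\hat R=-f\hat u_\infty$ on $\re\beta=\beta_1$, where $\beta_1>1+\alpha$ is chosen in the strip of Step 2. By Mellin inversion and the residue theorem,
\[
u(x)=\frac1{2\pi i}\Big(\int_{\re\beta=-1/2}-\int_{\re\beta=\beta_1}\Big)\frac{\hat R(\beta)}{f(\beta)}\,x^\beta\,d\beta=c_1+c_2x^s .
\]
Finally, as in \cite[Corollary 5.8]{AFR}, take a nonincreasing $\phi\not\equiv0$ in \eqref{1D}. The integrand has a sign, and so $c_2=0$.
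\end{proof}

\section{Linearization and De Giorgi iteration}\label{sec5}

Let $\ell$ be an affine function on $\R^m$. We say that \emph{$E$ is within $h$ of $\ell$ over $U\subset\R^m$} if
\[
\{t<\ell(z)-h\}\subset E\subset\{t<\ell(z)+h\}\qquad\text{in }X\cap(\R\times U).
\]
In case (N) this includes the exterior of the container. To treat boundary and interior scales together, in this section the wall is translated to $\{x_n=-d_j\}$, where \emph{either $d_j\equiv0$ or $d_j\to\infty$}.

\begin{prop}\label{prop-lin}
Let $E_j$ be $(\Lambda_j,\lambda_j)$-minimizers of order $s_j\in[s_0,1)$ in $B_{R_j}$, with $R_j\to\infty$, and let $q_j=\nabla\gamma_j(0)$. Let $\eps_j\to0$, and let $\ell_j$ be affine functions with $\ell_j(0)\to0$ and bounded slopes $a_j$. Assume that
\begin{equation}\label{hypA}
\Lambda_j+\lambda_j^{\alpha'}+(1+d_j)^{-s_j}|Y(q_j,a_j)|=o(\eps_j),
\end{equation}
and that $E_j$ is within $C_0\eps_j(1+|z|)^{1+\alpha}$ of $\ell_j$ over $\R^m$.

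Then, along a subsequence, there is an affine function $w$ such that $E_j$ is within $o(\eps_j)$ of $\ell_j+\eps_jw$ over every ball. Moreover, \eqref{hypA} holds with $a_j+\eps_j\nabla w$ in place of $a_j$.
\end{prop}

\begin{proof}
We may assume that $s_j\to s\in[s_0,1]$, $a_j\to a$ and $q_j\to q$. Let $D_j=\{z_m>-d_j\}$, and let $D$ be its limit, which is $\R^m_+$ or $\R^m$. Define
\[
\|\xi\|=|A_q(a\cdot\xi,\xi)|,\qquad\mu_j(\xi)=\|\xi\|^{-n-s_j},\qquad\nu_j=\int_{\{\xi_m>1\}}\xi\,\mu_j(\xi)\,d\xi .
\]
The norm $\|\cdot\|$ is Euclidean. By symmetry, $\nu_j$ is orthogonal to $\{z_m=0\}$ for this norm, and $(\nu_j)_m\ge c>0$. We call a function \emph{even} if it is invariant under the corresponding reflection. We use \eqref{B} with $\mu=\|\cdot\|^{-n-s}$. After a linear change of variables that preserves $D$, Theorem \ref{thm-liou} applies to this form.

Let $\langle z\rangle=(1+\|z\|^2)^{1/2}$, and choose $C_1$ with $C_0(1+|z|)^{1+\alpha}\le C_1\langle z\rangle^{1+\alpha}$. A \emph{test function} is a function $\eta\in C^2(\R^m)$, with bounded Hessian and growth $O(|z|^{1+\alpha})$, such that $\eta\le-C_1\langle z\rangle^{1+\alpha}$ outside a compact set. Constants may depend on $\eta$.

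\smallskip
\emph{Step 1: a Caccioppoli inequality.} Let $\psi_j=\ell_j+\eps_j\eta$, $\delta=|z_m+d_j|$ and $\varpi_j=\chi_{D_j}+(1-s_j)\delta^{-s_j}$. The weights $\varpi_j$ are bounded in $L^1_{\rm loc}$. We claim that, uniformly on bounded sets,
\begin{equation}\label{Hexp}
\HH_{\psi_j}(x)=2\eps_jL_j\eta(z)+o(\eps_j)\,\varpi_j(z),
\end{equation}
where
\begin{align*}
L_j\eta(z)&=(1-s_j)\,\PV\int_{D_j(z)}(\eta(z)-\eta(\zeta))\,\mu_j(\zeta-z)\,d\zeta\\
&=-\iota(z)(1-s_j)\,\delta^{-s_j}\,\nu_j\cdot\nabla\eta(z)+T_j\eta(z).
\end{align*}
Here $D_j(z)$ and $\iota$ are as in Lemma \ref{lem-H}, for the translated wall. The term $T_j\eta$ is the integral with $\eta(z)+\nabla\eta(z)\cdot(\zeta-z)$ in place of $\eta(z)$. On bounded sets,
\begin{equation}\label{T}
|T_j\eta|\le C\quad\text{in }D_j,\qquad|T_j\eta|\le C(1-s_j)\delta^{\alpha'-s_j}\quad\text{outside }D_j .
\end{equation}

To prove \eqref{Hexp} we use Lemma \ref{lem-H}. The error \eqref{freeze} is $o(\eps_j)\varpi_j$. By \eqref{dY},
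\[
Y(\nabla\gamma_j(\bar x),\nabla\psi_j)=Y(q_j,a_j)-2\eps_j\,\nu_j\cdot\nabla\eta+o(\eps_j),
\]
and the contribution of $Y(q_j,a_j)$ is controlled by \eqref{hypA}. In the double integral, $|R(\xi)|\le C\eps_j\min\{|\xi|^2,|\xi|^{1+\alpha}\}$. For $|\xi|\le N$ the kernel is $(1+o(1))(1-s_j)\mu_j(\xi)$, and the region $|\xi|>N$ contributes at most $C\eps_j(1-s_j)N^{\alpha-s_0}$. Since $N$ is arbitrary, \eqref{Hexp} follows. It also holds for $\eta=0$.

Now define
\[
f_j(T,z)=\chi_{E_j}(\ell_j(z)+\eps_jT,z),\qquad f_j^\eta(T,z)=f_j(T+\eta(z),z).
\]
The sets $A_j=\{T<0,\ f_j^\eta=0\}$ are uniformly bounded. Let $g_j(z)$ be the length of the section of $A_j$ over $z$, and let $e_j(c)=\eps_j^{-2}\Exc(\psi_j-c\eps_j)$ for $c\ge0$. Lemma \ref{lem-cal} and \eqref{Hexp} give
\begin{equation}\label{cacc}
e_j(0)\le\int g_j\,L_j\eta+o(1)\le C .
\end{equation}

\smallskip
\emph{Step 2: a lower bound for the excess.} For $\tau>0$ and $\xi\in\R^m$, let $G_j^c(\tau,\xi)$ be the measure of the set of $(T,z)$ such that
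\[
T+\tau<-c,\qquad z,\,z+\xi\in D_j,\qquad f_j^\eta(T,z)=0,\qquad f_j^\eta(T+\tau,z+\xi)=1 .
\]
We have $G_j^c(2\tau,2\xi)\le2G_j^c(\tau,\xi)$. Indeed, the set $\{T<-c\}\times D_j$ is convex, and $f_j^\eta$ equals either $0$ or $1$ at the midpoint.

Fix $N>0$. On the pairs counted by $G_j^c$ with $|\xi|<1$ and $\tau<N|\xi|$, we have $k=(1+o(1))(1-s_j)\mu_j(\xi)$. Let $\rho\le\frac12$. By the doubling inequality and a change of variables, the integral of $G_j^c\mu_j$ over $\{\rho<2^i|\xi|<2\rho,\ \tau<N|\xi|\}$ is at least $2^{-i(1-s_j)}$ times its value for $i=0$. Summing over $i\ge0$,
\begin{equation}\label{dyadic}
e_j(c)\ge(1-o(1))\,\frac{1-s_j}{1-2^{s_j-1}}\int_{\{\rho<|\xi|<2\rho\}}\int_0^{N|\xi|}G_j^c(\tau,\xi)\,\mu_j(\xi)\,d\tau\,d\xi,
\end{equation}
uniformly in $c\ge0$ and $\rho\le\frac12$. The fraction is at least $1/\log2$, and it converges to $1/\log2$ if $s=1$.

\smallskip
\emph{Step 3: the limit is a graph.} Along a subsequence, $f_j\to f$ weakly-$*$ in $L^\infty$. Then also $(1-f_j^\eta)\otimes f_j^\eta\to(1-f^\eta)\otimes f^\eta$ weakly-$*$. Let $j\to\infty$ and then $N\to\infty$ in \eqref{dyadic}. With
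\[
\Theta(z,\zeta)=\iint_{\{T<T'<0\}}(1-f^\eta(T,z))\,f^\eta(T',\zeta)\,dT\,dT',
\]
we obtain
\begin{equation}\label{theta}
\frac1{\log2}\int_{\{\rho<|\xi|<2\rho\}}\mu(\xi)\int_{D\cap(D-\xi)}\Theta(z,z+\xi)\,dz\,d\xi\le\liminf_j e_j(0)\le C .
\end{equation}
The integral of $\mu$ over the annulus tends to infinity as $\rho\to0$. By the continuity of translations in $L^1$, it follows that $\Theta(z,z)=0$ for a.e. $z\in D$. Since $\eta$ can be taken arbitrarily large on any ball, we have $(1-f(T,z))f(T',z)=0$ for a.e. $T<T'$ and $z\in D$. Hence $f=\chi_{\{T<w(z)\}}$ over $D$, for some function $w$ with $|w|\le C_1\langle z\rangle^{1+\alpha}$.

In case (N) with $d_j\equiv0$, we extend $w$ to $\{z_m<0\}$ by
\begin{equation}\label{wext}
\int_D(w(z)-w(\zeta))\,\mu(\zeta-z)\,d\zeta=0 .
\end{equation}
Let $x=(\ell_j(z)+\eps_jT,z)$, with $T$ bounded and $z$ in a compact subset of $\{z_m<0\}$. By \eqref{Hexp} with $\eta=0$,
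\begin{align*}
\mathcal N_{E_j}(x)&=\HH_{\ell_j}(x)+2\int_H\big(\chi_{\{t<\ell_j+\eps_jT\}}-\chi_{E_j}\big)(y)\,k(x,y)\,dy\\
&=2\eps_j(1-s_j)\Big(\int_D(T-w(\zeta))\,\mu(\zeta-z)\,d\zeta+o(1)\Big),
\end{align*}
uniformly in $x$. Therefore, by \eqref{ext},
\begin{equation}\label{extconv}
E_j\text{ is within }o(\eps_j)\text{ of }\ell_j+\eps_jw\text{ over compact subsets of }\{z_m<0\}.
\end{equation}
Thus in all cases the limit $f$ is a characteristic function, and $f_j\to f$ in $L^1_{\rm loc}$.

\smallskip
\emph{Step 4: the limit is a weak solution.} Let $g=\eta-w$, so that $f^\eta=\chi_{\{T<-g\}}$ and $g_j\to g_+$ in $L^1$. We claim that
\begin{equation}\label{liminf}
\tfrac12\mathcal B(g_+,g_+)-\mathcal B(g_-,g_+)\le\liminf_je_j(0).
\end{equation}
If $s<1$, restrict the integral defining $e_j(0)$ to $1/N<|z-\zeta|<N$, and let $j\to\infty$ and $N\to\infty$. The set $\{(T,T'):-g(z)<T<0,\ T<T'<-g(\zeta)\}$ has area
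\[
\tfrac12\big(g_+(z)-g_+(\zeta)\big)_+^2+g_+(z)g_-(\zeta).
\]
Multiplying by $(1-s)\mu$ and integrating over $Q$ gives \eqref{liminf}.

If $s=1$, we use \eqref{theta}, where now $\Theta(z,\zeta)=\frac12(g_+(z)-g_+(\zeta))_+^2$. After symmetrization, its left-hand side is
\[
\frac1{4\log2}\int_{\{\rho<|\xi|<2\rho\}}\mu(\xi)\int_{D\cap(D-\xi)}|g_+(z+\xi)-g_+(z)|^2\,dz\,d\xi .
\]
Mollify $g_+$ on compact subsets of $D$, use Jensen's inequality, and let $\rho\to0$. This shows that $g_+\in H^1(D)$, and that the lower limit of the expression is at least $\frac12\mathcal B(g_+,g_+)$. Since $\mathcal B(g_-,g_+)=0$, we again obtain \eqref{liminf}. In both cases, taking $\eta$ large on balls, we see that $w$ has locally finite energy.

We next pass to the limit in \eqref{cacc}. If $s<1$, then $L_j\eta$ converges in $L^1_{\rm loc}$ by dominated convergence, and $\int g_jL_j\eta\to\mathcal B(\eta,g_+)$. If $s=1$, the same limit holds provided that $\eta$ is even. Indeed, in that case $|\nu_j\cdot\nabla\eta|\le C\delta$, so the first term of $L_j\eta$ tends to zero. The term $T_j\eta$ converges boundedly to $-\frac12\int_{S^{m-1}}\partial^2_{\omega}\eta\,\mu(\omega)\,d\omega$ in $D$, and to $0$ outside. Evenness also makes the boundary term vanish in the integration by parts. When $D=\R^m$, evenness is not needed.

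Combining this with \eqref{liminf}, and writing $\eta=w+g_+-g_-$, we find
\begin{equation}\label{varineq}
\mathcal B(w,g_+)+\tfrac12\mathcal B(g_+,g_+)\ge0 .
\end{equation}

Let $0\le\phi\in C_c^\infty(\R^m)$ and $\kappa>0$, and let $\chi$ be an even cutoff equal to $1$ on the support of $\phi$. The function
\[
\eta_*=\chi(w+\kappa\phi)-(1-\chi)C_1\langle z\rangle^{1+\alpha}
\]
satisfies $(\eta_*-w)_+=\kappa\phi$. We approximate $\chi(w+\kappa\phi)$, in $L^2$ and in energy, by smooth functions supported in a fixed ball. If $s<1$, we average its translates by small vectors $h$ with $h_m>0$; this works because $Q+(h,h)\subset Q$. If $s=1$, we mollify, after an even reflection when $D=\R^m_+$. In this way $\eta_*$ is approximated by test functions for which \eqref{varineq} holds.

The positive part is continuous in the energy norm, so \eqref{varineq} holds with $g_+=\kappa\phi$. Letting $\kappa\to0$, we get $\mathcal B(w,\phi)\ge0$. The opposite inequality follows by passing to complements and changing the sign of $t$.

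By Theorem \ref{thm-liou}, $w$ is affine in $D$, and $\nu_j\cdot\nabla w=0$ if $D=\R^m_+$. The extension \eqref{wext} is then the same affine function. By \eqref{dY}, condition \eqref{hypA} holds for $a_j+\eps_j\nabla w$. Replacing $\ell_j$ by $\ell_j+\eps_jw$ and increasing $C_0$ and $C_1$, we may assume that $w=0$.

\smallskip
\emph{Step 5: uniform convergence.} Fix $R$ and $\kappa>0$. Let $\eta_0\le0$ be an even test function that vanishes in $B_R$, and let
\[
\eta=\eta_0+\kappa\big(\arctan z_m-\tfrac\pi2\big).
\]
Then $\eta<0$ everywhere, and $\eta\ge-\pi\kappa$ in $B_R$. If $d_j\equiv0$, then $\nu_j\cdot\nabla\eta\ge c\kappa-C\delta$ on bounded sets. By \eqref{Hexp} and \eqref{T}, for large $j$ we have in all cases
\[
\HH_{\psi_j}+\Lambda_j\le C\eps_j\qquad\text{at the points of }A_j\text{ with }z\in D_j .
\]
In case (N) with $d_j\equiv0$, the same formulas give a $\delta_0>0$ such that
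\[
\HH_{\psi_j}+(1-s_j)\Lambda_j<0\qquad\text{at the points of }A_j\text{ with }-\delta_0<z_m<0 .
\]
By \eqref{extconv}, $A_j$ has no points with $z_m\le-\delta_0$ when $j$ is large.

Let $V(c)=|A_j\cap\{T<-c,\ z\in D_j\}|$. Since $\eta<0=w$, we have $V(0)\to0$ as $j\to\infty$. Lemma \ref{lem-cal}, applied to $\psi_j-c\eps_j$, gives
\begin{equation}\label{up}
e_j(c)\le CV(c)\qquad\text{for all }c\ge0 .
\end{equation}

Let $b>0$ and $\rho\le\frac12$. The set $S=(0,b)\times\{\rho<|\xi|<2\rho,\ \xi_m>0\}$ has measure $c_0b\rho^m$. If $(T,z)$ is counted in $V(c+b)$, then $f_j^\eta(T+\tau,z+\xi)=1$ for all $(\tau,\xi)\in S$ outside a set of measure $V(c)$. Hence
\[
\int_SG_j^c\ge V(c+b)\,\big(c_0b\rho^m-V(c)\big).
\]
By \eqref{dyadic} with $N=b/\rho$, and by \eqref{up}, we deduce that
\begin{equation}\label{DG}
V(c)\le\tfrac12c_0b\rho^m\quad\Longrightarrow\quad V(c+b)\le C_2\,\frac{\rho^{1+s_0}}b\,V(c).
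\end{equation}
Here $C_2$ does not depend on $b,\rho,c$, and $j$ is large depending on $b/\rho$.

Choose $\rho_0\le\frac12$ with $C_2\rho_0^{1+s_0}\le\kappa/2$, and set $b_i=\kappa2^{-i/n}$ and $\rho_i=\rho_02^{-i/n}$. The ratio $b_i/\rho_i$ is constant, and $b_i\rho_i^m=2^{-i}\kappa\rho_0^m$. Take $j$ so large that $V(0)\le\frac12c_0\kappa\rho_0^m$. By \eqref{DG} and induction,
\[
V(b_0+\dots+b_{i-1})\le2^{-i}V(0)\qquad\text{for all }i .
\]
Thus $V(c_n\kappa)=0$, with $c_n=\sum_i2^{-i/n}$. Now apply Lemma \ref{lem-cal} once more, with $c=c_n\kappa$. The integrand on the right-hand side is strictly negative at exterior points, so the exterior part of $A_j\cap\{T<-c\}$ is null as well.

We have shown that $E_j\supset\{t<\ell_j-(\pi+c_n)\kappa\eps_j\}$ over $B_R$, for all large $j$. The opposite inclusion follows by passing to complements. Since $\kappa$ and $R$ are arbitrary, the proof is complete.
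\end{proof}

\section{Regularity by blow-up}\label{sec6}

We return to the wall $\{x_n=0\}$, and first iterate Proposition \ref{prop-lin}.

\begin{prop}\label{prop-iter}
Given $L$ and $\Lambda_0$, there are $\eps_1,C>0$ such that the following holds for all $s\in[s_0,1)$. Let $\ell$ be affine with $|\nabla\ell|\le L$, and let $x_*\in\overline H$ be a point of its graph with $Y(\nabla\gamma(\bar x_*),\nabla\ell)=0$. Let $E$ be a $(\Lambda_0,\eps_1)$-minimizer in $B_1(x_*)$ that is within $\eps_1$ of $\ell$ over $\R^m$.

Then, for every $z_0\in\overline{\R^m_+}$ with $(\ell(z_0),z_0)\in B_{1/2}(x_*)$, there is an affine function $\ell_{z_0}$, with $|\nabla\ell_{z_0}|\le C$, such that $E$ is within $Cr^{1+\alpha}$ of $\ell_{z_0}$ over $B_r(z_0)$ for all $r>0$. If $(z_0)_m=0$, then $Y(\nabla\gamma(\ell_{z_0}(z_0),z_0'),\nabla\ell_{z_0})=0$.
\end{prop}

\begin{proof}
Let $d=(z_0)_m$. For an affine function $l$, write $Y[l]=Y(\nabla\gamma(l(z_0),z_0'),\nabla l)$. For $r\in2^{\mathbb Z}$, consider the following property:
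\begin{itemize}
\item[$(F_r)$] There is an affine $l_r$ such that $E$ is within $r^{1+\alpha}$ of $l_r$ over $B_r(z_0)$, and $|Y[l_r]|\le r^\alpha$ if $r\ge d$.
\end{itemize}
Since $|Y[\ell]|\le C\eps_1$, for any given $r_0$ this holds with $l_r=\ell$ for all $r\ge r_0$, once $\eps_1$ is small. We will show that there is $r_0$, independent of $\eps_1\le\frac18$, with the following property: if $r\le r_0$ and $(F_\rho)$ holds for all $\rho\ge r$, with $l_\rho=\ell$ for $\rho\ge1$, then $(F_{r/2})$ holds.

Under this assumption, $|l_\rho-l_{2\rho}|\le C\rho^{1+\alpha}$ in $B_\rho(z_0)\cap\R^m_+$, and so $|\nabla l_\rho-\nabla l_{2\rho}|\le C\rho^\alpha$. By summation, $|\nabla l_r|\le C$, and $E$ is within $C(r+|z-z_0|)^{1+\alpha}$ of $l_r$ over $\R^m$. Comparing $l_r$ with $l_\rho$, where $\rho$ is the smallest dyadic number with $\rho\ge\max\{r,d\}$, we also get
\begin{equation}\label{defect}
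|Y[l_r]|\le C(r+d)^\alpha .
\end{equation}

Suppose that the implication fails for a sequence of configurations with $r_j\to0$. Set $\eps_j=r_j^\alpha$. After a dilation by $1/r_j$, we have $\Lambda_j\le\Lambda_0r_j^{s_0}$ and $\lambda_j\le r_j$, so that $\Lambda_j+\lambda_j^{\alpha'}=o(\eps_j)$. There are two cases.

If $d/r_j\to\infty$, we center the dilation at $(l_{r_j}(z_0),z_0)$. By \eqref{defect},
\[
(d/r_j)^{-s_j}|Y[l_{r_j}]|\le C\eps_j(r_j/d)^{s_0-\alpha}=o(\eps_j).
\]
If $d/r_j$ is bounded, we center it at the point of the graph of $l_{r_j}$ over $(z_0',0)$. By \eqref{defect} and \eqref{dY}, we can change the last component of the slope by $O(\eps_j)$ so that $Y(q_j,a_j)=0$.

In both cases Proposition \ref{prop-lin} applies. It gives an affine function $l$ such that $E$ is within $o(r_j^{1+\alpha})$ of $l$ over $B_{r_j}(z_0)$. In the second case it also gives $Y[l]=o(r_j^\alpha)$, and in the first case no condition on $Y$ is required. So $(F_{r_j/2})$ holds for large $j$, a contradiction.

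Hence $(F_r)$ holds for all dyadic $r$, and we take $\ell_{z_0}=\lim_{r\to0}l_r$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-eps}]
\emph{Step 1: inside the container.} Flatten the wall and dilate by $1/r$, as in Section \ref{sec2}. Let $\ell(z)=-z_m\cot\theta$, so that $Y(0,\nabla\ell)=0$. By Corollary \ref{cor-trap}, if $r$ is small and then $\eps_0$ is small, $E$ coincides with $\{t<\ell\}$ in $X\cap B_2$ outside an arbitrarily thin strip around the graph of $\ell$. Replace $E$ by $X\cap\{t<\ell\}$ outside $B_2$. The new set is a $(C,Cr)$-minimizer in $B_1$, and Proposition \ref{prop-iter} applies to it with $x_*=0$.

Define $u(z)=\ell_z(z)$ for $z\in\overline{\R^m_+}$ near $0$. For two such points, with $\varrho=|z_0-z_1|$, we have $|\ell_{z_0}-\ell_{z_1}|\le C\varrho^{1+\alpha}$ in $B_\varrho(z_0)\cap\R^m_+$. Hence $u\in C^{1,\alpha}$, $\nabla u(z)=\nabla\ell_z$, and $E=\{t<u\}$ in $H$ near $0$. On the wall we have $Y=0$, which means that the contact angle is $\theta$. This proves the theorem for (C).

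\emph{Step 2: outside the container.} Consider (N). Fix $z=(z',-\delta)$ near $0$ with $\delta>0$ small, and let $z_0=(z',0)$. Over $z$, the boundary of $E$ is confined to $|t-\ell_{z_0}(z)|\le C\delta^{1+\alpha}$.

We go back to the original set and coordinates. Let $p\in M\cap\partial\Omega$ be the point corresponding to $z_0$, and let $P_p$ and $H_p$ be the tangent half-spaces to $E$ and $\Omega$ at $p$. Their boundaries are orthogonal, and
\[
|(E\Delta P_p)\cap B_\varrho(p)|+|(\Omega\Delta H_p)\cap B_\varrho(p)|\le C\varrho^{n+\alpha}\qquad\text{for all }\varrho>0 .
\]
Let $N(x)=\int_\Omega(\chi_{E^c}-\chi_E)(y)|x-y|^{-n-s}dy$, and let $N_p$ be the same function for $P_p$ and $H_p$. Consider a ball of radius $c\delta$ around the point corresponding to $(\ell_{z_0}(z),z)$. Summing over dyadic annuli, and using $\alpha<s_0$, we have in this ball
\[
|D^i(N-N_p)|\le C\delta^{\alpha-s-i}\qquad\text{for }i=0,1,2 .
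\]
The function $N_p$ vanishes on $\partial P_p$, its normal derivative there is at least $c\delta^{-1-s}$, and $|D^iN_p|\le C\delta^{-s-i}$ for $i\le3$.

By the implicit function theorem, $\{N=0\}$ is a smooth hypersurface in this ball, if $c$ and $\delta$ are small. Its normal is within $C\delta^\alpha$ of that of $P_p$, and its curvature is at most $C\delta^{\alpha-1}$. By \eqref{ext} with $\Lambda=0$, we have $E=\{N<0\}$ there. So $E$ is a subgraph also over $\{z_m<0\}$, and the extended function $u$ satisfies
\[
|u(z)-\ell_{z_0}(z)|\le C\delta^{1+\alpha},\qquad|\nabla u(z)-\nabla u(z_0)|\le C\delta^\alpha,\qquad|D^2u(z)|\le C\delta^{\alpha-1}.
\]
Together with Step 1, these bounds show that $u\in C^{1,\alpha}$ across the wall.
\end{proof}

It remains to find a scale at which the flatness hypothesis holds. For this we let $s\uparrow1$. We denote by $P(E;U)$ the classical perimeter of $E$ in $U$.

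\begin{lem}\label{lem-limit}
Let $E_j$ be $(\Lambda_j,\lambda_j)$-minimizers of order $s_j\to1$ in $B_{R_j}$, with $R_j\to\infty$, $\Lambda_j,\lambda_j\to0$ and $\nabla\gamma_j(0)=0$. Then a subsequence of $E_j\cap H$ converges in $L^1_{\rm loc}$ to a set $E\subset H$ that minimizes $P(E;H)+\sigma P(E;\partial H)$ with respect to bounded perturbations.
\end{lem}

\begin{proof}
For a bounded Lipschitz open set $U$, let $J_j(G;U)=\int_{G\cap U}\int_{U\setminus G}K$, with the kernel of order $s_j$. We use three known facts \cite{BBM,Dav,ADM}, in which $c_*>0$ is a dimensional constant:
\begin{itemize}
\item if $J_j(G_j;U)$ is bounded, then $G_j$ is precompact in $L^1(U)$;
\item if $G_j\to G$ in $L^1(U)$, then $\liminf J_j(G_j;U)\ge c_*P(G;U)$;
\item if $G$ has finite perimeter in $U$, then $J_j(G;U)\to c_*P(G;U)$.
\end{itemize}
The first two facts and Lemma \ref{lem-dens} give a limit $E$ of locally finite perimeter. Passing to complements, we may assume that $\sigma\ge0$.

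Let $F\subset H$ have locally finite perimeter, with $E\Delta F\subset B_R$. Let $\tilde F=F$ in case (C), and let $\tilde F$ be the even reflection of $F$ in case (N). We compare $E_j$ with $F_j=(\tilde F\cap B_\rho)\cup(E_j\setminus B_\rho)$, where $\rho\in(R,R+1)$.

Consider first the pairs inside $B_\rho$, where $k=(1+o(1))K$. In case (C), their contribution to the energy of a set $G\subset H$ is
\[
(1+o(1))\big[(1-\sigma)J_j(G;B_\rho\cap H)+\sigma J_j(G;B_\rho)\big].
\]
In case (N), it is at least $(1+o(1))J_j(E_j;B_\rho\cap H)$ for $E_j$. For $F_j$ it is
\[
(1+o(1))\big[J_j(\tilde F;B_\rho)-J_j(\tilde F;B_\rho\setminus\overline H)\big],
\]
which tends to $c_*P(F;B_\rho\cap H)$ because $P(\tilde F;\partial H)=0$.

The pairs with exactly one point in $B_\rho$ contribute a nonnegative amount for $E_j$. We show that their contribution for $F_j$ tends to zero. Those with exactly one point in $H$ contribute $O(1-s_j)$, since the two regions meet only along $\partial B_\rho\cap\partial H$. For $x\in H\cap B_\rho$ and $y\in H\setminus B_\rho$, we have
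\[
|\chi_{F_j}(x)-\chi_{F_j}(y)|\le|\chi_F(x)-\chi_F(y)|+\chi_{E_j\Delta E}(y).
\]
Multiply by $k$, integrate, and average over $\rho\in(R,R+1)$. The first term gives at most
\[
2\int_{B_{R+1}}\int_{\R^n}|\chi_F(x)-\chi_F(y)|\min\{|x-y|,1\}\,k\,dy\,dx=O(1-s_j).
\]
The second gives at most $C\int_{(E_j\Delta E)\cap H}(1+|y|)^{-n-s_0}dy$, which tends to $0$. So both terms tend to zero for some $\rho$, along a subsequence.

Passing to the limit in the minimality inequality, we obtain
\[
P(E;B_\rho\cap H)+\sigma P(E;B_\rho\cap\partial H)\le P(F;B_\rho\cap H)+\sigma P(F;B_\rho\cap\partial H).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm-N} and \ref{thm-C}]
Let $n_*=8$ in case (N), and in case (C) with $|\sigma|$ small. Let $n_*=5$ otherwise. We use the following classical result \cite{Gr,Tay,DPM,CEL}. For a minimizer of $P(E;H)+\sigma P(E;\partial H)$, there is a closed set $S\subset\partial H$ such that, near each point of $\partial H\setminus S$ on the interface, the interface is a $C^1$ hypersurface that meets $\partial H$ at the angle $\arccos(-\sigma)$. The set $S$ has dimension at most $n-n_*$, and is empty if $n<n_*$.

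Call a point of $M$ \emph{regular} if the conclusion of the theorem holds near it with $C^1$ in place of $C^{1,\alpha}$. Let $\Sigma$ be the closed set formed by the other points of $M$.

\emph{Step 1: the interior.} Inside $\Omega$, the set $E$ is locally an almost minimizer of the fractional perimeter. By \cite{CRS,CG,CV}, if $s$ is close to $1$, then $\Sigma\cap\Omega$ is empty for $n\le7$ and has dimension at most $n-8$ in general.

\emph{Step 2: the wall.} Let $d>n-n_*$, with $d>0$. We claim that there is $s_*<1$ such that the following holds for $s\ge s_*$ and every almost minimizer $E$. For all $x\in\Sigma\cap\partial\Omega$ and all $r\le r_1(E,\Omega)$, the set $\Sigma\cap\partial\Omega\cap\overline{B_r(x)}$ is covered by finitely many balls centered on $\Sigma\cap\partial\Omega$, with $\sum r_i^d\le r^d/2$. If $n<n_*$, we claim that $\Sigma\cap\partial\Omega$ is empty.

Otherwise, there are counterexamples with $s_j\to1$, at radii as small as we wish. After a rigid motion, a dilation and a flattening, they satisfy the hypotheses of Lemma \ref{lem-limit}. Let $E_\infty$ be the limit, and let $S$ be its singular set on the wall. Cover $S\cap\overline{B_2}$ by finitely many open balls with $\sum(4r_i)^d\le\frac12$, using no balls if $n<n_*$.

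For large $j$, these balls cover all the singular points of $E_j$ in $\partial H\cap\overline{B_2}$. Indeed, if not, such points $x_j$ converge to some $x\notin S$. By Lemma \ref{lem-dens}, $x$ lies on the interface of $E_\infty$. So, at some small fixed scale around $x$, the set $E_\infty$ is as close as we wish to a wedge of angle $\arccos(-\sigma)=\lim_j\theta(s_j,\sigma)$. For large $j$, Theorem \ref{thm-eps} with $s_0=\frac12$ then applies to $E_j$ at this scale. Its constants do not depend on $j$, so $x_j$ is regular, a contradiction.

Discard the balls that contain no singular point, and recenter the others at singular points. Going back to the original coordinates, we contradict the choice of the counterexamples. This proves the claim. Iterating the covering, as in \cite{SSA}, we get $\mathcal H^d(\Sigma\cap\partial\Omega)=0$.

\emph{Step 3: the exponent.} At a regular point on the wall, Theorem \ref{thm-eps} applies at a small scale with $s_0=s$ and any admissible $\alpha$. At a regular interior point, we zoom in and replace the configuration outside a ball by a half-space in $H$, orthogonal to a flat wall at positive distance. Proposition \ref{prop-iter}, for (C) with $\sigma=0$, then gives $C^{1,\alpha}$ regularity for every $\alpha<s$.

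Finally, in case (N), let $x\in\partial\Omega\setminus M$. Near $x$, the container is occupied by a single phase. By \eqref{ext} and the first estimate in the proof of Corollary \ref{cor-trap}, this phase fills a whole neighborhood of $x$. Hence $\partial E\cap\overline\Omega=M$, and the proof is complete.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ADM} L. Ambrosio, G. De Philippis, L. Martinazzi, \emph{Gamma-convergence of nonlocal perimeter functionals}, Manuscripta Math. 134 (2011).

\bibitem{AFR} A. Audrito, J.-C. Felipe-Navarro, X. Ros-Oton, \emph{The Neumann problem for the fractional Laplacian: regularity up to the boundary}, Ann. Sc. Norm. Super. Pisa Cl. Sci. 24 (2023). Numbering as in arXiv:2006.10026.

\bibitem{BDV} M. Badran, S. Dipierro, E. Valdinoci, \emph{Nonlocal free boundary minimal surfaces}, arXiv:2508.00337.

\bibitem{BBM} J. Bourgain, H. Brezis, P. Mironescu, \emph{Another look at Sobolev spaces}, in: Optimal Control and Partial Differential Equations, IOS, 2001.

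\bibitem{Cab} X. Cabr\'e, \emph{Calibrations and null-Lagrangians for nonlocal perimeters and an application to the viscosity theory}, Ann. Mat. Pura Appl. 199 (2020).

\bibitem{CRS} L. Caffarelli, J.-M. Roquejoffre, O. Savin, \emph{Nonlocal minimal surfaces}, Comm. Pure Appl. Math. 63 (2010).

\bibitem{CV} L. Caffarelli, E. Valdinoci, \emph{Regularity properties of nonlocal minimal surfaces via limiting arguments}, Adv. Math. 248 (2013).

\bibitem{CG} M. C. Caputo, N. Guillen, \emph{Regularity for non-local almost minimal boundaries and applications}, arXiv:1003.2470.

\bibitem{CEL} O. Chodosh, N. Edelen, C. Li, \emph{Improved regularity for minimizing capillary hypersurfaces}, Ars Inven. Anal. (2025), Paper No. 2.

\bibitem{Dav} J. D\'avila, \emph{On an open question about functions of bounded variation}, Calc. Var. Partial Differential Equations 15 (2002).

\bibitem{DPM} G. De Philippis, F. Maggi, \emph{Regularity of free boundaries in anisotropic capillarity problems and the validity of Young's law}, Arch. Ration. Mech. Anal. 216 (2015).

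\bibitem{DMV} S. Dipierro, F. Maggi, E. Valdinoci, \emph{Minimizing cones for fractional capillarity problems}, Rev. Mat. Iberoam. 38 (2022).

\bibitem{DRV} S. Dipierro, X. Ros-Oton, E. Valdinoci, \emph{Nonlocal problems with Neumann boundary conditions}, Rev. Mat. Iberoam. 33 (2017).

\bibitem{DRVW} S. Dipierro, X. Ros-Oton, E. Valdinoci, M. Weidner, \emph{The Neumann problem for the fractional Laplacian: optimal regularity via the Mellin transform}, arXiv:2510.13340.

\bibitem{Fall1} M. M. Fall, \emph{Entire $s$-harmonic functions are affine}, Proc. Amer. Math. Soc. 144 (2016).

\bibitem{Fall2} M. M. Fall, \emph{Regional fractional Laplacians: boundary regularity}, J. Differential Equations 320 (2022).

\bibitem{FR} M. M. Fall, X. Ros-Oton, \emph{Global Schauder theory for minimizers of the $H^s(\Omega)$ energy}, J. Funct. Anal. 283 (2022).

\bibitem{Gr} M. Gr\"uter, \emph{Optimal regularity for codimension one minimal surfaces with a free boundary}, Manuscripta Math. 58 (1987).

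\bibitem{MV} F. Maggi, E. Valdinoci, \emph{Capillarity problems with nonlocal surface tension energies}, Comm. Partial Differential Equations 42 (2017).

\bibitem{MS} V. Maz'ya, T. Shaposhnikova, \emph{On the Bourgain, Brezis, and Mironescu theorem concerning limiting embeddings of fractional Sobolev spaces}, J. Funct. Anal. 195 (2002).

\bibitem{Pag} V. Pagliari, \emph{Halfspaces minimise nonlocal perimeter: a proof via calibrations}, Ann. Mat. Pura Appl. 199 (2020).

\bibitem{SSA} R. Schoen, L. Simon, F. J. Almgren, \emph{Regularity and singularity estimates on hypersurfaces minimizing parametric elliptic variational integrals}, Acta Math. 139 (1977).

\bibitem{Tay} J. E. Taylor, \emph{Boundary regularity for solutions to various capillarity and free boundary problems}, Comm. Partial Differential Equations 2 (1977).

\end{thebibliography}

\end{document}
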